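\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{ssc}{Strengthened Saxl Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\la}{\lambda}
\newcommand{\bS}{{\bf S}}
\newcommand{\bD}{{\bf D}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bE}{{\bf E}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}

\title[The Saxl square and the Hecke algebra]{The Saxl square and projective modules \\ for the Hecke algebra at $q=-1$}
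\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the square of the staircase character of $\Sy_n$ contains every projective indecomposable character of the complex Hecke algebra at $q=-1$. This is the quantised form of the strengthened Saxl conjecture of Bessenrodt, Bowman and Sutton, and it sharpens the recently proved conjecture of Saxl. It follows that each irreducible character occurs in the Saxl square at least as many times as its Specht module has composition factors at $q=-1$. We also obtain criteria for a projective module to be a summand of the square in characteristic~2, where the full conjecture remains open.
\end{abstract}

\maketitle

\section*{Introduction}

The square of the staircase character is projective at the prime 2. One can therefore ask which irreducible characters it contains, and also which projective indecomposable characters it contains. The first question was settled in 2026. This paper is about the second.

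\medskip
\noindent{\bf Kronecker positivity:}
Throughout, $\rho=\rho(k)=(k,k-1,\dots,1)$ and $n=k(k+1)/2$. We write
$$\chi^\rho\chi^\rho=\sum_{\la\vdash n}g(\rho,\rho,\la)\chi^\la .$$
Saxl conjectured in 2012 that all these coefficients are positive (see \cite{PPV}). Positivity was proved for partitions comparable to $\rho$ in \cite{Ike}, for double hooks in \cite{Bes}, for almost all partitions in \cite{LS}, and for characters of 2-height zero in \cite[Theorem B]{BBS}. The analogue for the tensor cube was proved in \cite{HR}. Saxl's conjecture itself was proved by OpenAI \cite{OAI} in September 2026. Slonim \cite{Slo} has given an exposition, and notes that the argument yields a recursive lower bound in terms of Kostka and Littlewood--Richardson numbers. That proof takes place over $\CC$ and uses complete reducibility at each inductive step.

\medskip
\noindent{\bf Modular representation theory:}
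Over a field $\Bbbk$ of characteristic 2, the Specht module $\bS^\Bbbk(\rho)$ is simple and projective. Hence
$$\bE_k:=\bS^\Bbbk(\rho)\otimes\bS^\Bbbk(\rho)\cong\bigoplus_{\nu}G(\rho,\rho,\nu)\,\bP^\Bbbk(\nu),$$
where the $\bP^\Bbbk(\nu)$ are the projective indecomposable modules, labelled by the 2-regular partitions of $n$. Bessenrodt, Bowman and Sutton \cite{BBS} proposed the following, and proved it for those $\nu$ which label simple Specht modules.

\begin{ssc}
For every $2$-regular $\nu\vdash n$, we have $G(\rho,\rho,\nu)>0$.
\end{ssc}

Reduction modulo 2 factors through the Hecke algebra $H^\CC_{-1}(n)$. Let $d^\CC_{\la\mu}$ be the decomposition numbers of this algebra, and let $\Psi^\mu=\sum_\la d^\CC_{\la\mu}\chi^\la$, for $\mu$ 2-regular, be its projective indecomposable characters. Every projective character of $\Sy_n$ for the prime 2 is a sum of the $\Psi^\mu$. So there are non-negative integers $G_{-1}(\rho,\rho,\mu)$ with
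$$\chi^\rho\chi^\rho=\sum_\mu G_{-1}(\rho,\rho,\mu)\,\Psi^\mu .$$
Our main result is the strengthened conjecture for this Hecke algebra.

\begin{thmA}
For every $k\geq1$ and every $2$-regular $\mu\vdash n$, we have $G_{-1}(\rho,\rho,\mu)>0$.
\end{thmA}

Theorem A implies Saxl's conjecture, and our proof does not assume that conjecture. There is no formal implication in the other direction. For instance, $\Psi^{(6)}+\Psi^{(4,2)}+\Psi^{(3,2,1)}$ contains every irreducible character of $\Sy_6$ but does not involve $\Psi^{(5,1)}$.

\medskip
\noindent{\bf Applications to Kronecker coefficients:}
The lower bounds of \cite[Theorem C]{BBS} use a single column of the decomposition matrix, which must be labelled by a simple Specht module. Theorem A lets us use all columns of the Hecke decomposition matrix at once.

\begin{thmB}
For every $\la\vdash n$, the coefficient $g(\rho,\rho,\la)$ is at least $\sum_\mu d^\CC_{\la\mu}$, the number of composition factors of the Specht module $\bS^\CC_{-1}(\la)$.
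\end{thmB}

\noindent{\bf The tensor square in characteristic 2:}
Both theorems rest on a statement about arbitrary $\Bbbk\Sy_n$-modules. Cut $\{1,\dots,n\}$ into consecutive intervals of lengths $2k-1,2k-5,2k-9,\dots$, which we call {\sf bands}. For a $\Bbbk\Sy_n$-module $M$, let $M^\natural$ be the common kernel of the elements
\begin{equation}\label{mod2}\tag{$*$}
(s_i+s_{i+1})(1+s_is_{i+1}s_i)\qquad\text{and}\qquad
\Big(\sum_{w\in\langle s_{i+1},s_{i+2}\rangle}w\Big)(1+s_i),
\end{equation}
where $\{i,i+1,i+2\}$, respectively $\{i,\dots,i+3\}$, is required to lie within one band.

\begin{thmC}
For every finite-dimensional $\Bbbk\Sy_n$-module $M$, we have $\dim\Hom_{\Sy_n}(\bE_k,M)\geq\dim M^\natural$.
\end{thmC}

To prove Theorem C we use the triangular tensor of \cite{Ike}, the band projection and matrix evaluation of \cite{OAI}, and a lemma of \cite{Slo}. The new points are as follows. In characteristic~2, the band has a quotient which is presented by the relations \eqref{mod2}. These relations lift to the Hecke algebra. Finally, the lifted relations have a non-zero solution in every simple module at $q=-1$, because its restriction contains a large simple Specht module.

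We do {\em not} prove the Strengthened Saxl Conjecture in characteristic 2. Theorem A gives it for each simple module which lifts to the Hecke algebra (Corollary \ref{char2}). In Section \ref{more} we show that Theorem C misses the basic spin module, and we treat that module by another argument.

\section{The Hecke algebra}

Let $A$ be a commutative ring, let $v\in A$ be a unit, and put $u=-v^{-1}$. The Hecke algebra $H^A(r)$ has generators $h_1,\dots,h_{r-1}$, subject to the braid relations and $(h_i-v)(h_i-u)=0$. The usual generators are $T_i=vh_i$, and the usual parameter is $q=v^2$. The standard basis is $\{h_w\mid w\in\Sy_r\}$. The Dipper--James Specht modules $\bS^A(\la)$ are obtained by base change from free $\ZZ[v^{\pm1}]$-modules, and $h_i$ acts on $\bS^A((r))$ as $v$. All modules below have finite rank. We use the following rings.
\begin{itemize}
\item $F=\QQ(v)$. Here the algebra is split semisimple and the Specht modules are its simple modules. They obey the same branching rule and Young's rule as for $\CC\Sy_r$.
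\item $\mathcal O=\ZZ_2[\sqrt{-1}]$ and its field of fractions $K$, with $v=\sqrt{-1}$, so that $q=-1$.
\item The residue field $\Bbbk=\mathbb F_2$ of $\mathcal O$. Here $u=v=1$ and $H^\Bbbk(r)=\Bbbk\Sy_r$.
\end{itemize}
Hecke algebras are split over every field. So $H^K(r)$ has the same decomposition matrix as $H^\CC_{-1}(r)$, and nothing is lost by taking $\Bbbk=\mathbb F_2$.

\subsection{Modular representation theory}
The {\sf residue} of a node $(a,b)$ is $b-a$ modulo 2. We need the following standard facts; see \cite{Mat} for all of them, and \cite[Section 4]{JM} for the last.
\begin{itemize}
\item[(H1)] The simple $H^K(r)$-modules are the heads $\bD^K(\mu)$ of the $\bS^K(\mu)$ with $\mu$ 2-regular. The multiplicity $d^\CC_{\la\mu}=[\bS^K(\la):\bD^K(\mu)]$ is 1 if $\mu=\la$, and is 0 unless $\mu\trianglerighteq\la$.
\item[(H2)] The restriction of $\bS^K(\la)$ to $H^K(r-1)$ has the same composition factors as the sum of the $\bS^K(\gamma)$, where $\gamma$ is obtained from $\la$ by removing a node.
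\item[(H3)] Two partitions of $r$ label modules in the same block if and only if they have the same 2-core. Equivalently, they have the same number of nodes of each residue.
\item[(H4)] If $\mu$ is 2-regular, and within each column of $\mu$ the hook lengths all have the same parity, then $\bS^K(\mu)$ is simple.
\end{itemize}

\subsection{Brauer reciprocity and the adjustment matrix}
Choose an $H^{\mathcal O}(n)$-lattice $L_\mu$ in $\bD^K(\mu)$, and let $\overline L_\mu=L_\mu\otimes_{\mathcal O}\Bbbk$. Let $\bD^\Bbbk(\nu)$ be the head of $\bP^\Bbbk(\nu)$. The entries of the {\sf adjustment matrix} are $a_{\mu\nu}=[\overline L_\mu:\bD^\Bbbk(\nu)]$, and
$$[\bS^\Bbbk(\la):\bD^\Bbbk(\nu)]=\sum_\mu d^\CC_{\la\mu}a_{\mu\nu}.$$
By Brauer reciprocity, $\bP^\Bbbk(\nu)$ has ordinary character $\sum_\mu a_{\mu\nu}\Psi^\mu$. The $\Psi^\mu$ are linearly independent by (H1). Therefore
\begin{equation}\label{adjust}
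G_{-1}(\rho,\rho,\mu)=\sum_\nu a_{\mu\nu}\,G(\rho,\rho,\nu)=\dim\Hom_{\Sy_n}(\bE_k,\overline L_\mu).
\end{equation}

\section{Cubic and quartic relations in Specht modules}

\begin{defn}\label{null}
In the Hecke algebra we set
\begin{align*}
\xi_i&=(h_i-h_{i+1})(1+h_ih_{i+1}h_i),\\
\pi_i&=\Big(\sum_{w\in\langle s_{i+1},s_{i+2}\rangle}u^{\ell(w)}h_w\Big)\Big((u+u^2+u^3)h_i+1-u^2-u^3\Big).
\end{align*}
Let $I$ be an interval of integers. A vector $y$ is {\sf $I$-null} if $\xi_iy=0$ whenever $\{i,i+1,i+2\}\subseteq I$, and $\pi_iy=0$ whenever $\{i,\dots,i+3\}\subseteq I$. We write {\sf $r$-null} when $I=\{1,\dots,r\}$. For an $H^A(n)$-module $M$, we let $M^\natural$ consist of the vectors which are $I$-null for every band $I$.
\end{defn}

Over $\Bbbk$, these elements become those of \eqref{mod2}, so the two definitions of $M^\natural$ agree.

\begin{thm}\label{specht}
If $\sigma$ is a partition with $\sigma_1+\sigma_2+\sigma_3\geq r$, then $\bS^K(\sigma)$ contains a non-zero $r$-null vector.
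\end{thm}

We first work over $F$. Let $\Omega_r=\sum_{w\in\Sy_r}h_w$. Cubic relations such as $\xi_i$ define the deformed parastatistics algebra studied by Loday and Popov \cite{LP}. The next two lemmas are a version of the fact that this algebra contains every Schur module, and we prove them directly.

\begin{lem}\label{cubic}
We have $\xi_i\Omega_r=0$ for $1\leq i\leq r-2$. Moreover, $\xi_1$ has rank one on $\bS^F(2,1)$.
\end{lem}

\begin{proof}
The element $\Omega_r$ has $\sum_{w\in\langle s_i,s_{i+1}\rangle}h_w$ as a left factor. So we may take $r=3$ and check on each simple module. On the one-dimensional modules, $h_1-h_2$ is zero. On $\bS^F(2,1)$ we may take
$$h_1=\begin{pmatrix}v&0\\1&u\end{pmatrix},\qquad h_2=\begin{pmatrix}u&1\\0&v\end{pmatrix}.$$
Then $h_1-h_2$ is invertible, and
$$1+h_1h_2h_1=\begin{pmatrix}1&-1\\-1&1\end{pmatrix},\qquad
\Omega_3=(u+v)\begin{pmatrix}1&1\\1&1\end{pmatrix}.$$
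Both claims follow.
\end{proof}

\begin{lem}\label{shuffle}
For every $\kappa\vdash r$, we have $\Omega_r\bS^F(\kappa)\neq0$.
\end{lem}

\begin{proof}
Let $\mathsf t$ be the $\kappa$-tableau with $1,\dots,r$ entered down successive columns, and let $C$ be its column stabiliser. By Young's rule, there is a non-zero $y\in\bS^F(\kappa)$ with $h_iy=uy$ for all $s_i\in C$. Rescale $y$ so that it lies in the Specht module over $\QQ[v]_{(v-1)}$ and is non-zero at $v=1$. Its specialisation is alternating under $C$, so it is a non-zero multiple of the polytabloid $e_{\mathsf t}$.

Let $d$ run over the minimal length representatives of the cosets $dC$. Then
$$\Omega_ry=\Big(\sum_{w\in C}u^{\ell(w)}\Big)\sum_dh_dy,$$
and the scalar is non-zero in $F$. It is therefore enough to show that $\sum_dde_{\mathsf t}\neq0$ over $\QQ$. In tensor space, $e_{\mathsf t}$ is the concatenation of one alternating tensor for each column, and $\sum_dde_{\mathsf t}$ is the shuffle product of these tensors. The shuffle algebra over $\QQ$ is a polynomial ring \cite[Theorem 6.1]{Reu}, so this product is non-zero.
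\end{proof}

\begin{lem}\label{quartic}
Let $M$ be an $H^F(4)$-module with no summand $\bS^F(1^4)$. If $y\in M$ and $\xi_1y=\xi_2y=0$, then $\pi_1y=0$.
\end{lem}

\begin{proof}
We may assume that $M$ is simple. The first factor $\mathsf a$ of $\pi_1$ is an antisymmetriser on three letters, so it annihilates the Specht modules with at most two rows. This leaves $M=\bS^F(2,1,1)$.

Let $P$ be the module induced from the representation $h_2,h_3\mapsto u$. It has a basis $p_1,\dots,p_4$ with
$$h_ip_i=p_{i+1},\qquad h_ip_{i+1}=p_i+(u+v)p_{i+1},\qquad h_ip_j=up_j\quad(j\neq i,i+1).$$
We write vectors in coordinates. The vector $(1,u,u^2,u^3)$ spans a copy $P_0$ of $\bS^F(1^4)$, and $P\cong P_0\oplus M$.

As an $H^F(3)$-module, $\langle p_1,p_2,p_3\rangle$ is the sum of $\bS^F(1^3)$ and $\bS^F(2,1)$. By Lemma \ref{cubic}, the kernel of $\xi_1$ on this space has dimension two. It is spanned by $(1,u,u^2)$ and $\Omega_3p_1=(1+u)(1,1,1)$. Also $\xi_1p_4=0$. Thus $\xi_1$ kills $c=(c_1,\dots,c_4)$ exactly when $c_3-c_2=u(c_2-c_1)$. In the same way, $\xi_2$ kills $c$ exactly when $c_4-c_3=u(c_3-c_2)$. The common kernel is spanned by $P_0$ and $x=(1,1,1,1)$, so it remains to show that $\pi_1x\in P_0$.

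We have
$$\mathsf ac=(1+u^2)\big((1+u^2+u^4)c_1p_1+(c_2+uc_3+u^2c_4)(p_2+up_3+u^2p_4)\big).$$
This lies in $P_0$ if and only if
$$\theta(c):=c_2+uc_3+u^2c_4-u(1+u^2+u^4)c_1$$
vanishes. Now $h_1x=(1,1+u-u^{-1},u,u)$, and so
$$\theta(x)=(1+u^2)(1-u)(1+u+u^2),\qquad \theta(h_1x)=u^{-1}(1+u^2)(1-u)(u^3+u^2-1).$$
Hence $(u+u^2+u^3)\theta(h_1x)+(1-u^2-u^3)\theta(x)=0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{specht}]
Choose a partition $\kappa\subseteq\sigma$ of $r$ with at most three rows. The restriction of $\bS^F(\sigma)$ to $H^F(r)$ contains $\bS^F(\kappa)$. By Lemma \ref{shuffle} there is a non-zero $y\in\Omega_r\bS^F(\kappa)$, and by Lemma \ref{cubic} it is killed by $\xi_1,\dots,\xi_{r-2}$. The restriction of $\bS^F(\kappa)$ to $\langle h_i,h_{i+1},h_{i+2}\rangle$ has no summand $\bS^F(1^4)$. So Lemma \ref{quartic} shows that $y$ is $r$-null.

Being $r$-null is a homogeneous system of linear equations with coefficients in $\ZZ[v^{\pm1}]$. The rank of such a system cannot increase under specialisation. Hence it still has a non-zero solution when $v=\sqrt{-1}$.
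\end{proof}

\section{The Hecke algebra and simple Specht submodules}

We now pass from Specht modules to arbitrary modules at $q=-1$.

\begin{thm}\label{simple}
Let $k\geq2$. Every non-zero $H^K(n)$-module contains a non-zero $(2k-1)$-null vector.
\end{thm}

We record the consequence that we need before giving the proof.

\begin{cor}\label{natural}
If $M$ is a non-zero $H^K(n)$-module, then $M^\natural\neq0$.
\end{cor}

\begin{proof}
For $k\leq1$ we have $M^\natural=M$. For $k\geq2$, the $(2k-1)$-null vectors form a non-zero subspace $M'$. This subspace is stable under $h_{2k},\dots,h_{n-1}$, which commute with $h_1,\dots,h_{2k-2}$. It is therefore a module for the Hecke algebra of rank $n-(2k-1)=|\rho(k-2)|$. Since $M^\natural=(M')^\natural$, the result follows by induction.
\end{proof}

Let $\mu$ be a 2-regular partition with $m$ rows. Its {\sf gaps} are the positive integers $\mu_j-\mu_{j+1}$ for $1\leq j<m$. The next lemma is a special case of the modular branching rule of Kleshchev and Brundan \cite{Bru}, and has a short direct proof.

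\begin{lem}\label{branch}
Suppose that the first even gap of $\mu$ is $\mu_j-\mu_{j+1}$. Let $\mu^-$ be the $2$-regular partition obtained by removing the last node of row $j$. Then $\bD^K(\mu^-)$ is a composition factor of the restriction of $\bD^K(\mu)$.
\end{lem}

\begin{proof}
By (H1) and (H2), $\bD^K(\mu^-)$ occurs in the restriction of $\bS^K(\mu)$. So it occurs in the restriction of some composition factor $\bD^K(\nu)$ of $\bS^K(\mu)$, and hence in the restriction of $\bS^K(\nu)$. Therefore $\nu\trianglerighteq\mu$, and $\mu^-\trianglerighteq\gamma$ for some $\gamma$ obtained from $\nu$ by removing a node.

Put $d_a=\sum_{b\leq a}(\nu_b-\mu_b)$. The two dominance relations give $d_a\in\{0,1\}$ for $a<j$, and $d_a=0$ for $a\geq j$. Thus $\nu$ and $\mu$ agree below row $j$, and they differ by at most one node in each of the first $j$ rows.

By the choice of $j$, the last nodes of the first $j$ rows of $\mu$ all have the same residue. Every node of $\mu\setminus\nu$ has this residue, and every node of $\nu\setminus\mu$ has the other one. By (H3), this forces $\nu=\mu$.
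\end{proof}

\begin{eg}
For $\mu=(7,5,3)$, repeated use of the lemma gives $(6,5,3)$, then $(6,4,3)$, and then $(5,4,3)$. The last partition has only odd gaps.
\end{eg}

\begin{proof}[Proof of Theorem \ref{simple}]
It suffices to treat a simple module $D=\bD^K(\mu)$. Let $m$ be the number of rows of $\mu$.

If the first even gap is in row $j$, then $j$ applications of Lemma \ref{branch} remove one node from each of the rows $j,j-1,\dots,1$. This makes the first $j$ gaps odd and leaves the other gaps unchanged. We do this for each even gap in turn. The result is a 2-regular partition $\tau$ with $m$ rows and only odd gaps, such that $\bD^K(\tau)$ is a composition factor of the restriction of $D$ to $H^K(s)$, where $s=|\tau|$. We have removed at most $\binom m2$ nodes, and $\tau\supseteq\rho(m)$. Hence
\begin{equation}\label{size}
s+\binom m2\geq\max\{n,m^2\}.
\end{equation}

The component of the restriction of $D$ in the block of $\tau$ is non-zero. Let $\bD^K(\sigma)$ be a simple {\em submodule} of this component. By (H1) and (H2), $\sigma$ dominates a partition contained in $\mu$, so it has at most $m$ rows.

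The $m$ beta-numbers $\tau_j+m-j$ all have the same parity. Removing a domino subtracts 2 from one beta-number, so the number of odd beta-numbers depends only on the 2-core. Thus the numbers $\sigma_j+m-j$ also have a common parity. In other words, $\sigma_j-\sigma_{j+1}$ is odd for $1\leq j<m$. Adjacent hook lengths in a column of $\sigma$ differ by $\sigma_j-\sigma_{j+1}+1$, which is even. So (H4) gives $\bD^K(\sigma)=\bS^K(\sigma)$.

By Theorem \ref{specht}, it remains to show that $t:=\sigma_1+\sigma_2+\sigma_3$ is at least $2k-1$. If $m=1$, then $t=n\geq2k-1$. If $m=2$, then $t=s\geq\max\{n-1,3\}\geq2k-1$.

Now let $m\geq3$. Since $\sigma_1>\dots>\sigma_m$, we have $\sigma_j\leq t/3+2-j$ for $3\leq j\leq m$. Also $t=\sum_{j=1}^3(t/3+2-j)$. Therefore
$$s\leq\sum_{j=1}^m\Big(\frac t3+2-j\Big)=\frac{m(t+3)}3-\binom m2 .$$
With \eqref{size}, this gives $m(t+3)/3\geq\max\{n,m^2\}\geq m\sqrt n$, and so $t\geq3\sqrt n-3$. Finally,
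$$9n-(2k+1)^2=\tfrac12(k^2+k-2)>0,$$
and hence $t>2k-2$.
\end{proof}

\section{Bands and the tensor square in characteristic 2}

In this section we work over $\Bbbk$, and the indices of tensor factors are permuted by the symmetric group. Let $U$ have basis $e_1,e_2,\dots,e_k$. For a set partition $\mathcal P$ of a finite set $X$ with parts of size at most $k$, put
$$e_{\mathcal P}=\bigotimes_{Y\in\mathcal P}\ \Big(\sum_{\phi}\bigotimes_{y\in Y}e_{\phi(y)}\Big)\in U^{\otimes X},$$
where $\phi$ runs over the bijections $Y\to\{1,\dots,|Y|\}$. This is the polytabloid whose columns are the parts of $\mathcal P$. In particular, $\bS^\Bbbk(\rho)$ is spanned by the $e_{\mathcal P}$ whose parts have sizes $k,k-1,\dots,1$.

We label the nodes of $\rho$ by $1,\dots,n$ as follows. The first band labels the two outer antidiagonals, in the zigzag order
$$(k,1),\ (k-1,1),\ (k-1,2),\ (k-2,2),\ \dots,\ (1,k).$$
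The other nodes form $\rho(k-2)$, and we label them recursively. Let $\mathcal R$ and $\mathcal C$ be the partitions into rows and into columns. As in \cite{Ike,OAI}, we consider $z_k=e_{\mathcal R}\otimes e_{\mathcal C}\in\bE_k$.

\begin{thm}\label{band}
Let $M$ be a $\Bbbk\Sy_n$-module and let $y\in M^\natural$. Then there is a homomorphism $f\colon\bE_k\to M$ with $f(z_k)=y$.
\end{thm}

Theorem C follows at once, since the image of the linear map $f\mapsto f(z_k)$ contains $M^\natural$.

\subsection{A single band}
Let $r\geq3$ be odd. A {\sf near-matching} is a partition of $\{1,\dots,r\}$ into pairs and one singleton. Let $T_r$ be the span of the $e_{\mathcal P}$ for near-matchings $\mathcal P$. Put $b_r=e_{\mathcal P_0}\otimes e_{\mathcal Q_0}$, where
$$\mathcal P_0=\{1\},\{2,3\},\dots,\{r-1,r\},\qquad \mathcal Q_0=\{1,2\},\dots,\{r-2,r-1\},\{r\}.$$
For $r=2k-1$, these are the restrictions of $\mathcal R$ and $\mathcal C$ to the first band. The next lemma is stated over $\CC$ in \cite[Lemma 4.3]{Slo}, and we repeat its proof over $\Bbbk$.

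\begin{lem}\label{cyclic}
The vector $b_r$ generates $T_r\otimes T_r$.
\end{lem}

\begin{proof}
The pairs of two near-matchings $\mathcal P$ and $\mathcal Q$ form an alternating path, which joins the two singletons, together with some alternating cycles. If there is no cycle, then $e_{\mathcal P}\otimes e_{\mathcal Q}$ is in the $\Sy_r$-orbit of $b_r$.

Otherwise, let $\{a,b\}\in\mathcal P$ lie on a cycle, and let $\{c\}$ be the singleton of $\mathcal P$. Let $\mathcal P'$ and $\mathcal P''$ be obtained from $\mathcal P$ by exchanging $c$ with $a$ and with $b$, respectively. Then $e_{\mathcal P}=e_{\mathcal P'}+e_{\mathcal P''}$. Each of $\mathcal P'$ and $\mathcal P''$ forms one cycle fewer with $\mathcal Q$, so we are done by induction.
\end{proof}

Let $J_r$ be the left ideal of $\Bbbk\Sy_r$ generated by $\xi_1,\dots,\xi_{r-2}$ and $\pi_1,\dots,\pi_{r-3}$. Put $W_r=\Bbbk\Sy_r/J_r$.

\begin{prop}\label{present}
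There is a homomorphism $T_r\otimes T_r\to W_r$ which sends $b_r$ to $1+J_r$.
\end{prop}

\begin{proof}
Identify $w\in\Sy_r$ with the word $x_{w(1)}\cdots x_{w(r)}$ in non-commuting variables, so that left multiplication renames the variables. Put $c_{ab}=x_ax_b+x_bx_a$. On three and four letters, respectively,
$$\xi_1=c_{13}x_2+x_2c_{13},\qquad \pi_1=c_{12}c_{34}+c_{13}c_{24}+c_{14}c_{23}.$$
Thus $W_r$ is the space of multilinear words modulo two kinds of relations: each $c_{ab}$ commutes with the other variables, and $c_{ab}c_{cd}+c_{ac}c_{bd}+c_{ad}c_{bc}=0$.

By relations of the first kind, $W_r$ is spanned by the elements
\begin{equation}\label{span}
\Big(\prod_{\{a,b\}\in\mathcal M}c_{ab}\Big)x_{i_1}\cdots x_{i_d},\qquad i_1<\dots<i_d,
\end{equation}
where $\mathcal M$ is a perfect matching of the complement of $\{i_1,\dots,i_d\}$. For $a<b<c<d'$, a relation of the second kind replaces the crossing $c_{ac}c_{bd'}$ by $c_{ab}c_{cd'}+c_{ad'}c_{bc}$. Each new term has a smaller product of arc lengths, because
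$$(c-a)(d'-b)=(b-a)(d'-c)+(d'-a)(c-b).$$
So the elements \eqref{span} with $\mathcal M$ non-crossing already span $W_r$.

Now take commuting indeterminates $\alpha_j,\beta_j,\gamma_j$, and put
$$X_j=\begin{pmatrix}\alpha_j&\beta_j\\ \gamma_j&\alpha_j\end{pmatrix}.$$
In characteristic 2, the matrix $X_aX_b+X_bX_a$ is the scalar $\beta_a\gamma_b+\beta_b\gamma_a$, and these scalars satisfy the Pl\"ucker relation. So the substitution $x_j\mapsto X_j$ respects both kinds of relations. Taking the $(1,1)$ entry gives an $\Sy_r$-equivariant map $\ev$ from $W_r$ to the polynomial ring.

We claim that $\ev$ is injective. The image of \eqref{span} has degree $d$ in the $\alpha_j$, and its part of that degree is
$$\alpha_{i_1}\cdots\alpha_{i_d}\prod_{\{a,b\}\in\mathcal M}(\beta_a\gamma_b+\beta_b\gamma_a).$$
In the lexicographic order with $\beta_1>\gamma_1>\beta_2>\gamma_2>\cdots$, the leading monomial of this product over $\mathcal M$ is $\prod_{a<b}\beta_a\gamma_b$. It records the left and right ends of the arcs, and these determine a non-crossing matching. The images of our spanning elements are therefore linearly independent, which proves the claim.

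Following \cite{OAI}, define an equivariant map from $T_r\otimes T_r$ to the polynomial ring by restricting
$$(e_{a_1}\otimes\dots\otimes e_{a_r})\otimes(e_{a'_1}\otimes\dots\otimes e_{a'_r})\longmapsto\prod_j(X_j)_{a_ja'_j}\qquad(a_j,a_j'\in\{1,2\}).$$
Let $\epsilon=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Each pair of $\mathcal P_0$ or $\mathcal Q_0$ contracts two indices with $\epsilon$. So $b_r$ is sent to the $(1,1)$ entry of
$$X_1(\epsilon X_2^T\epsilon)X_3(\epsilon X_4^T\epsilon)\cdots X_r .$$
Since $\epsilon X_j^T\epsilon=X_j$, this entry is $\ev(1+J_r)$. By Lemma \ref{cyclic}, the whole of $T_r\otimes T_r$ is sent into $\ev(W_r)$. Composing with the inverse of $\ev$ gives the required map.
\end{proof}

\subsection{The induction}
The projection in the following proof is the band projection of \cite{OAI}.

\begin{proof}[Proof of Theorem \ref{band}]
For $k\leq1$, the group is trivial and $z_k$ spans $\bE_k$. Let $k\geq2$ and $r=2k-1$. Put $B=\{1,\dots,r\}$, and let $\Gamma=\Sy_r\times\Sy_{n-r}$ be the stabiliser of $B$.

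Let $p$ be the projection of $U^{\otimes n}$ onto the span of the basis tensors in which $e_1$ and $e_2$ together occupy exactly the positions in $B$. On the remaining positions we rename $e_j$ as $e_{j-2}$. Then $p(e_{\mathcal P})=0$ unless $B$ meets every part $Y$ of $\mathcal P$ in $\min\{2,|Y|\}$ points. When this condition holds, $p(e_{\mathcal P})$ is the tensor product of the polytabloids of the restrictions of $\mathcal P$ to $B$ and to its complement. Hence we have a $\Gamma$-homomorphism
$$p\otimes p\colon\bE_k\longrightarrow(T_r\otimes T_r)\boxtimes\bE_{k-2},\qquad z_k\longmapsto b_r\boxtimes z_{k-2}.$$

The $r$-null vectors in $M$ form a $\Bbbk\Sy_{n-r}$-module $M'$, and $y\in(M')^\natural$. By induction, there is a homomorphism $f'\colon\bE_{k-2}\to M'$ with $f'(z_{k-2})=y$. As $J_rM'=0$, the rule $(w+J_r)\boxtimes e\mapsto wf'(e)$ defines a $\Gamma$-homomorphism $W_r\boxtimes\bE_{k-2}\to M$. Combining this with $p\otimes p$ and Proposition \ref{present}, we obtain a $\Gamma$-homomorphism $f_0\colon\bE_k\to M$ with $f_0(z_k)=y$. Put
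$$f=\sum_{w\in\Sy_n/\Gamma}w\circ f_0\circ w^{-1}\in\Hom_{\Sy_n}(\bE_k,M).$$

Suppose that $f_0(w^{-1}z_k)\neq0$. Then $wB$ meets every row and every column of $\rho$ in the same number of nodes as $B$ does. The column counts show that the sum of the column indices is the same over $wB$ as over $B$. But $B$ consists of the rightmost nodes of each row, so it is the unique set with its row counts for which this sum is maximal. Hence $wB=B$. Only the trivial coset contributes to $f(z_k)$, and so $f(z_k)=y$.
\end{proof}

\section{Kronecker coefficients and the strengthened conjecture}

\begin{proof}[Proof of Theorem A]
Let $\mu\vdash n$ be 2-regular. The intersection $L_\mu\cap\bD^K(\mu)^\natural$ is a direct summand of $L_\mu$ as an $\mathcal O$-module. Its reduction is therefore a subspace of $\overline L_\mu$ of dimension $\dim_K\bD^K(\mu)^\natural$, and this subspace lies in $(\overline L_\mu)^\natural$. By \eqref{adjust}, Theorem C and Corollary \ref{natural},
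$$G_{-1}(\rho,\rho,\mu)=\dim\Hom_{\Sy_n}(\bE_k,\overline L_\mu)\geq\dim(\overline L_\mu)^\natural\geq\dim_K\bD^K(\mu)^\natural>0.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem B]
We have $g(\rho,\rho,\la)=\sum_\mu d^\CC_{\la\mu}G_{-1}(\rho,\rho,\mu)$. Now apply Theorem A.
\end{proof}

\begin{eg}
For $k=3$, we have
$$\chi^\rho\chi^\rho=\Psi^{(6)}+\Psi^{(5,1)}+2\Psi^{(4,2)}+5\Psi^{(3,2,1)}.$$
The Specht modules labelled by $(6)$, $(5,1)$, $(4,2)$, $(4,1^2)$ and $(3^2)$ have $1,2,2,3$ and $1$ composition factors. The corresponding Kronecker coefficients are $1,2,3,4$ and $2$.
\end{eg}

For 2-separated partitions, the composition factors are given by \cite[Theorem A]{BBS}, whose notation we use in the next statement.

\begin{cor}
If $\tau^\alpha_\beta$ is a $2$-separated partition of $n$, then
$$g(\rho,\rho,\tau^\alpha_\beta)\geq\sum_\nu c(\nu^T,\alpha^T,\beta),$$
where $c$ denotes a Littlewood--Richardson coefficient. In particular, a framed staircase $\tau^{(a)}_{(1^b)}$ occurs in the Saxl square with multiplicity at least $\min\{a,b\}+1$.
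\end{cor}

We now state what has been proved in characteristic 2.

\begin{cor}\label{char2}
For every $2$-regular $\mu\vdash n$, there is some $\nu$ with $a_{\mu\nu}>0$ and $G(\rho,\rho,\nu)>0$. Moreover, $\bP^\Bbbk(\nu)$ is a direct summand of $\bE_k$ in each of the following cases:
\begin{itemize}
\item[$(i)$] $\bD^\Bbbk(\nu)$ is the reduction modulo $2$ of a simple $H^K(n)$-module;
\item[$(ii)$] $\bD^\Bbbk(\nu)^\natural\neq0$.
\end{itemize}
\end{cor}

\begin{proof}
The first statement and $(i)$ follow from Theorem A and \eqref{adjust}. Part $(ii)$ is Theorem C.
\end{proof}

Case $(i)$ includes the partitions satisfying Carter's criterion. It therefore recovers the bounds for Carter--Saxl pairs in \cite[Theorem C]{BBS}.

\section{More projective summands}\label{more}

\subsection{A character criterion}
The following is a modular version of the character criterion of Pak, Panova and Vallejo \cite{PPV} and its refinement in \cite{PP}, and it is proved by the same idea. Let $\varphi^\nu$ be the Brauer character of $\bD^\Bbbk(\nu)$, and let $\delta=(2k-1,2k-5,\dots)$.

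\begin{prop}\label{ppv}
For $k\geq2$, we have $G(\rho,\rho,\nu)\geq|\varphi^\nu(\delta)|$.
\end{prop}

\begin{proof}
On the alternating group, $\chi^\rho$ splits as $\chi^++\chi^-$, and both summands have 2-defect zero. By \cite[Section 2.5]{JK}, the function $|\chi^+-\chi^-|^2$ vanishes except on elements of cycle type $\delta$. On those elements it equals $\prod_i\delta_i$, the order of their centraliser in $\Sy_n$. Summing over the elements of odd order, put
$$a=\frac1{n!}\sum\big(|\chi^+|^2+|\chi^-|^2\big)\varphi^\nu,\qquad
b=\frac1{n!}\sum\big(\chi^+\overline{\chi^-}+\chi^-\overline{\chi^+}\big)\varphi^\nu .$$
Each of these is half the pairing of a projective character of the alternating group with a Brauer character, so $a,b\geq0$. We have $a+b=G(\rho,\rho,\nu)$ and $a-b=\varphi^\nu(\delta)$, and the result follows.
\end{proof}

\subsection{The basic spin module}
Let $k\geq3$, and let $D$ be the basic spin module for $\Bbbk\Sy_n$. It is simple, and its Brauer character takes the value $\pm2^{\lfloor(c-1)/2\rfloor}$ on an element of odd order with $c$ cycles \cite{Wal}. By Proposition \ref{ppv}, its projective cover is a summand of $\bE_k$.

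However, $D^\natural=0$. Indeed, the character values force a 3-cycle to have no non-zero fixed vector in $D$. So $(s_i+s_{i+1})^2$ acts as the identity, and $\xi_iy=0$ means that the transposition $(i,i+2)$ fixes $y$. A vector of $D^\natural$ is thus fixed by $(1,3)$ and $(3,5)$, and hence by a 3-cycle, so it is zero.

Theorem C alone therefore cannot prove the Strengthened Saxl Conjecture. We do not know how to treat a simple module to which neither Corollary \ref{char2} nor Proposition \ref{ppv} applies.

\end{document}
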